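\documentclass{amsart}

\usepackage{amssymb}

\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\SH}{\mathrm{SH}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title{Proper forcing and the higher Souslin hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Solovay and Tennenbaum \cite{ST} showed, using no large cardinals, that a finite support iteration of ccc posets can destroy all $\aleph_1$-Souslin trees. The iteration theorems for closed posets with higher chain conditions, from that of Shelah \cite{ShelahMA} to that of Cummings, D{\v z}amonja and Neeman \cite{CDN}, are attempts to lift this method to larger cardinals. The classical test problem for such attempts is to force $\SH_\kappa$, the statement that there are no $\kappa$-Souslin trees, for a regular $\kappa \ge \aleph_2$.

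Laver and Shelah \cite{LS} obtained $2^\mu = \mu^+$ together with $\SH_{\mu^{++}}$ by $\mu^+$-directed closed forcing, but they needed a weakly compact cardinal. It has long been believed that this is unavoidable (see \cite{LHR}). Rinot \cite{RinotGCH} proved that it is when $2^{\mu^+} = \mu^{++}$ also holds, but that equation fails in the Laver--Shelah model. Without it the known bounds are much weaker. Shelah and Stanley \cite{SS1} showed that $\mu^{++}$ must be inaccessible in $L$, and Lambie-Hanson and Rinot \cite{LHR} raised this to Mahlo for uncountable $\mu$.

We will prove that the hypothesis of Laver and Shelah is optimal for proper forcing. If $\kappa \ge \aleph_2$ is regular in a proper forcing extension of $L$ where $\SH_\kappa$ holds and $2^{\aleph_0} \le \kappa$, then $\kappa$ is weakly compact in $L$. For $\kappa \ge \aleph_3$ we get a weakly compact cardinal in $L$ whatever the size of the continuum. In particular no iteration of countably closed posets, whatever its chain condition, can force $\SH_\kappa$ over $L$ from less, provided that the iteration is itself countably closed.

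The method also gives two results about arbitrary models of set theory. If $0^\sharp$ does not exist, then there is a $\lambda^+$-Souslin tree for every singular cardinal $\lambda$; this was known when $2^\lambda = \lambda^+$ \cite{Jensen, ShelahDiamonds}. And if $\square_{\omega_1}$ holds and $2^{\aleph_0} \le \aleph_2$, then there is an $\aleph_2$-Souslin tree. Under $\square_{\omega_1}$ and CH this was known given a further hypothesis, such as $2^{\aleph_1} = \aleph_2$, a generalised Martin's Axiom \cite{SS2} or $\diamondsuit$ \cite{LHR}. It raises the Shelah--Stanley bound for CH${}+\SH_{\aleph_2}$ from an inaccessible to a Mahlo cardinal. We do not settle whether a weakly compact cardinal is needed in arbitrary models.

We build many trees at once and show that one of them is Souslin. This idea comes from the super-Souslin trees of \cite{SS1}. The trees are defined using Todorcevic's walks on ordinals \cite{Todorcevic}, and a colouring theorem of Rinot and Zhang \cite{RZ} lets us do without cardinal arithmetic.

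Section \ref{background} reviews square sequences and lists the results that we quote. In Section \ref{main} we state and prove the main theorem, treating successors of singular cardinals on the way. Section \ref{further} contains the result about $\square_{\omega_1}$ and some open problems.

\section{Background} \label{background}

Throughout, $\kappa \ge \aleph_2$ is a regular cardinal. A {\em $\kappa$-Souslin tree} is a tree of height $\kappa$ with no chain or antichain of size $\kappa$. We write $\oplus$ for symmetric difference, $\acc(C)$ for the set of $\beta \in C$ with $\beta = \sup(C \cap \beta) > 0$, and $\Cof(\theta)$ for the class of ordinals of cofinality $\theta$. The least size of a $\subseteq$-cofinal subset of $[\kappa]^\theta$ is $\cf([\kappa]^\theta)$.

\begin{definition}
A {\em coherent sequence on $\kappa$} is a sequence $(C_\gamma)_{\gamma < \kappa}$ such that $C_0 = \emptyset$, $C_{\gamma+1} = \{\gamma\}$, $C_\gamma$ is club in $\gamma$ for limit $\gamma$, and $C_\beta = C_\gamma \cap \beta$ whenever $\beta \in \acc(C_\gamma)$. It {\em avoids} $S$ if every $\acc(C_\gamma)$ is disjoint from $S$. A {\em thread} is a club $D \subseteq \kappa$ with $D \cap \beta = C_\beta$ for all $\beta \in \acc(D)$.
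\end{definition}

As usual $\square(\kappa)$ says that some coherent sequence on $\kappa$ has no thread. The principle $\square_\lambda$, which implies $\square(\lambda^+)$, says that some coherent sequence on $\lambda^+$ has $\otp(C_\gamma) \le \lambda$ for all $\gamma$.

Given a coherent sequence and $\beta \le \gamma$, the {\em walk from $\gamma$ to $\beta$} is the sequence $\gamma = \gamma_0 > \dots > \gamma_n = \beta$ where $\gamma_{i+1} = \min(C_{\gamma_i} \setminus \beta)$.

\begin{remark} \label{walkremark}
Let $\sigma \le \gamma$ with $\sigma$ a limit ordinal. For all large enough $\alpha < \sigma$, the walk from $\gamma$ to $\alpha$ and the walk from $\sigma$ to $\alpha$ have the same points below $\sigma$.

To see this let $\gamma_0 > \dots > \gamma_n$ be the walk from $\gamma$ to $\sigma$, with $n > 0$. For $i < n-1$ the set $C_{\gamma_i} \cap \sigma$ is bounded in $\sigma$, so for large $\alpha$ the walk to $\alpha$ reaches $\gamma_{n-1}$. The set $C_{\gamma_{n-1}} \cap \sigma$ is either bounded in $\sigma$ or equal to $C_\sigma$, and in both cases the assertion follows.
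\end{remark}

We will use the following weak club principle.

\begin{definition}
For an infinite cardinal $\mu$, $W(\kappa, \mu)$ says that there exist $S \subseteq \kappa \cap \Cof(\omega)$ and $(A_\sigma)_{\sigma \in S}$ such that:
\begin{enumerate}
\item Some coherent sequence on $\kappa$ avoids $S$.
\item $A_\sigma \subseteq \sigma$ and $\vert A_\sigma \vert \le \mu$.
\item For every unbounded $H \subseteq \kappa$ there is $\sigma \in S$ with $\sup(H \cap A_\sigma) = \sigma$.
\end{enumerate}
\end{definition}

If a coherent sequence avoids $S \subseteq \Cof(\omega)$, we may replace $C_\sigma$ for each $\sigma \in S$ by a cofinal subset of $\sigma$ of order type $\omega$. The new sequence is still coherent and still avoids $S$.

We quote the following facts.

\begin{itemize}

\item[(F1)] (Jensen \cite{Jensen}, see \cite{Devlin}.) If $V = L$ and $\kappa$ is not weakly compact, then there is a stationary $S \subseteq \kappa \cap \Cof(\omega)$ such that $\diamondsuit(S)$ holds and some coherent sequence on $\kappa$ avoids $S$.

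\item[(F2)] (\cite{Jensen, Todorcevic}.) If $\kappa$ is not weakly compact in $L$ then $\square(\kappa)$ holds. If $\nu$ is regular and uncountable and $\nu^+$ is not Mahlo in $L$, then $\square_\nu$ holds.

\item[(F3)] (See \cite{Devlin}.) If $0^\sharp$ exists then every uncountable cardinal is weakly compact in $L$. If not, then by the Covering Lemma $\square_\lambda$ holds for all singular $\lambda$, and $\cf([\kappa]^\theta) = \kappa$ for all uncountable cardinals $\theta < \kappa$.

\item[(F4)] (Schimmerling \cite{Schimmerling}, who proves much more.) If $\nu \ge \aleph_2$ is regular and both $\square(\nu)$ and $\square_\nu$ fail, then $0^\sharp$ exists.

\item[(F5)] (Rinot and Zhang \cite{RZ}.) If $\nu \ge \aleph_2$ is regular and $\square(\nu)$ holds, then so does $\mathrm{Pr}_1(\nu, \nu, \nu, \aleph_1)$. That is, there is $c : [\nu]^2 \to \nu$ with the following property. Given $\tau < \nu$ and $\nu$ many pairwise disjoint subsets of $\nu$ of the same countable order type, there are two of them, $x$ and $y$, such that $x$ lies entirely below $y$ and $c$ has constant value $\tau$ on $x \times y$.

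\end{itemize}

\section{A lower bound theorem} \label{main}

\begin{theorem} \label{mainthm}
Let $V$ be a generic extension of $L$ by a proper forcing poset. In $V$, let $\kappa \ge \aleph_2$ be regular and assume that there are no $\kappa$-Souslin trees.
\begin{enumerate}
\item If $2^{\aleph_0} \le \kappa$, then $\kappa$ is weakly compact in $L$.
\item If $\kappa \ge \aleph_3$, then at least one of $\kappa$ and $\aleph_2$ is weakly compact in $L$.
\end{enumerate}
\end{theorem}

The only consequence of properness that we use is that stationary subsets of $[\kappa]^{\aleph_0}$ in $L$ remain stationary in $V$. This will give us $W(\kappa, \aleph_0)$, and most of the work goes into the following theorem of ZFC.

\begin{theorem} \label{clubthm}
Let $\mu$ be an infinite cardinal with $\nu = \mu^+ < \kappa$, and assume one of the following:
\begin{enumerate}
\item[(a)] $\kappa^\mu = \kappa$, and $\kappa$ is not the successor of a cardinal of cofinality at most $\mu$.
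\item[(b)] $\mu$ is regular and uncountable, $\square(\nu)$ holds, and $\cf([\kappa]^\nu) = \kappa$.
\end{enumerate}
If $W(\kappa, \mu)$ holds then there is a $\kappa$-Souslin tree.
\end{theorem}

We first describe the idea of the proof. Since $2^{<\kappa}$ may exceed $\kappa$, we cannot guess initial segments of antichains. Instead we build trees $T_k$ for $k < \nu$, where level $\gamma$ of $T_k$ consists of the finite modifications of a set $t_k(\gamma) \subseteq \gamma$. If every $T_k$ has a large antichain, we select one node from each antichain above a given level, and there are only $\kappa$ many codes for such selections. At $\sigma \in S$ we have $\mu$ candidate codes, and we try different candidates in different trees. So when one candidate is right, some $t_k(\sigma)$ runs through the $k^{\rm th}$ antichain after a finite change low down.

The difficulty is to pass this on to $t_k(\gamma)$ for $\gamma > \sigma$, because attempts made at higher levels may interfere. We arrange that only finitely many attempts lie between $\sigma$ and $\gamma$, and that finitely many attempts never spoil all the successful trees. Then at a single high level $\gamma$ there are so many successes that some chain meets some antichain twice.

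\subsection*{Codes}

Fix an infinite cardinal $\mu$ and let $\nu = \mu^+$. The candidates will be distributed among the trees by a partial function $F$ from $\nu \times \nu$ to $\mu \times \nu$. The equation $F(k, \zeta) = (p, j)$ will mean that an attempt with label $\zeta$ tries the $j^{\rm th}$ entry of candidate $p$ in the tree $T_k$.

\begin{definition}
Let $F$ be as above, let $Q$ be a function on $\nu$, let $g$ be a function with $Y \subseteq \dom(g) \subseteq \nu$, and let $\zeta_0 < \nu$. The pair $(Q, \zeta_0)$ {\em predicts $g$ on $Y$} if for all $\zeta \in [\zeta_0, \nu)$, all $p < \mu$ and all finite $a \subseteq \nu \setminus \{\zeta\}$, there are $k \in Y$ and $j < \nu$ such that:
\begin{enumerate}
\item $F(k, \zeta) = (p, j)$ and $Q(j) = g(k)$.
\item $F(k, \zeta')$ is undefined for every $\zeta' \in a$.
\end{enumerate}
\end{definition}

The second part of the next lemma is a relative of Sierpi\'nski's onto mapping principle, for which see \cite{IR}.

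\begin{lemma} \label{predlemma}
\begin{enumerate}
\item There is $F$ such that $(Q, 0)$ predicts $g$ on $\mu$ whenever $Q \restriction \mu = g \restriction \mu$.
\item If $\mu$ is regular and uncountable and $\square(\nu)$ holds, then there is $F$ with the following property: whenever $\vert \dom(g) \vert = \nu$ and $\ran(g) \subseteq \ran(Q)$, there is $\zeta_0 < \nu$ such that $(Q, \zeta_0)$ predicts $g$ on $\dom(g) \cap \zeta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix distinct functions $z_\zeta : \mu \to 2$ for $\zeta < \nu$, and let $P$ be the set of finite partial functions from $\mu$ to $2$. If $a$ is finite and $\zeta \notin a$, then some $w \in P$ {\em separates $\zeta$ from $a$}, meaning that $w \subseteq z_\zeta$ and $w \not\subseteq z_{\zeta'}$ for $\zeta' \in a$.

For (1), enumerate $P \times \mu$ as $(w_k, p_k)_{k < \mu}$. Let $F(k, \zeta) = (p_k, k)$ if $k < \mu$ and $w_k \subseteq z_\zeta$, and leave it undefined otherwise.

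For (2), fix a $\square(\nu)$-sequence $(C_\gamma)_{\gamma < \nu}$ and surjections $e_\varepsilon : \mu \to \varepsilon$ for $0 < \varepsilon < \nu$. For $\tau = (n, j) \in \omega \times \mu$ and $k < \zeta < \nu$ let $G_\tau(k, \zeta) = e_\varepsilon(j)$, where $\varepsilon$ is the point $n$ moves before the end of the walk from $\zeta$ to $k$. If this makes no sense let $G_\tau(k, \zeta) = 0$. In the next two claims $f$ is any partial function from $\nu$ to $\nu$ with $\vert \dom(f) \vert = \nu$.

\smallskip

\noindent Claim 1: For every $\alpha < \nu$ there are $\tau$ and a set $Z \subseteq \dom(f) \setminus \alpha$ of order type $\omega$ such that, for each $\zeta \ge \sup(Z)$, we have $G_\tau(k, \zeta) = f(k)$ for all but finitely many $k \in Z$.

\smallskip

Let $E$ be the club of $\xi > 0$ such that $f[\xi] \subseteq \xi = \sup(\dom(f) \cap \xi)$. There are $\nu$ many $\varepsilon \in \Cof(\omega)$ such that $(E \cap \varepsilon) \setminus C_\varepsilon$ is cofinal in $\varepsilon$. Otherwise Fodor's lemma would give $\alpha'$ and a stationary set of $\varepsilon \in \acc(E)$ above $\alpha'$ with $E \cap [\alpha', \varepsilon) \subseteq C_\varepsilon$. For $\varepsilon < \varepsilon'$ in this set we would have $\varepsilon \in \acc(C_{\varepsilon'})$, so the union of these sets $C_\varepsilon$ would be a thread.

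For each of these $\nu$ many $\varepsilon$, cofinally many $k \in \dom(f) \cap \varepsilon$ satisfy $f(k) < k^\varepsilon$, where $k^\varepsilon = \min(C_\varepsilon \setminus k)$. Indeed this holds whenever $\sup(C_\varepsilon \cap \xi) < k < \xi$ for some $\xi \in (E \cap \varepsilon) \setminus C_\varepsilon$. Choose a countable cofinal set $Z_\varepsilon \subseteq \varepsilon$ of such $k$, and choose $\eta_\varepsilon < \mu$ so that $f(k) \in e_{k^\varepsilon}[\eta_\varepsilon]$ for all $k \in Z_\varepsilon$.

Now take $\varepsilon_i$ for $i < \mu$ with a common value $\eta = \eta_{\varepsilon_i}$, each greater than $\alpha$ and than the supremum of the earlier ones. Let $\gamma < \nu$ be above them all. By Remark \ref{walkremark} we may choose $k_i \in Z_{\varepsilon_i}$, above $\alpha$ and the earlier $\varepsilon_{i'}$, so that the walk from $\gamma$ to $k_i$ passes through $k_i^{\varepsilon_i}$. Let $\tau_i = (n_i, j_i) \in \omega \times \eta$, where this point is $n_i$ moves before the end of the walk and $e_{k_i^{\varepsilon_i}}(j_i) = f(k_i)$.

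Since $\vert \omega \times \eta \vert < \mu$, there is $I \subseteq \mu$ of order type $\omega$ on which $\tau_i$ has a constant value $\tau$. Let $Z = \{k_i : i \in I\}$ and $\sigma = \sup(Z)$, so that $k_i^{\varepsilon_i} < \sigma$ for $i \in I$. If $\zeta \ge \sigma$, then by Remark \ref{walkremark} the walks to $k_i$ from $\zeta$ and from $\gamma$ have the same points below $\sigma$ for all large $i \in I$. This proves Claim 1.

By (F5) fix a colouring $c$ as described there, with values in $\omega \times \mu$. Let $G(k, \zeta) = G_{c(k, \zeta)}(k, \zeta)$.

\smallskip

\noindent Claim 2: If $\mathcal B$ is a family of $\nu$ many pairwise disjoint nonempty finite subsets of $\nu$, then there are $b \in \mathcal B$ and $k \in \dom(f) \cap \min(b)$ with $G(k, \zeta) = f(k)$ for all $\zeta \in b$.

\smallskip

Fix $\tau$ which works in Claim 1 for unboundedly many $\alpha$. For $i < \nu$ choose a set $Z_i$ as in Claim 1 for this $\tau$, and a set $b_i \in \mathcal B$. Do this so that the $b_i$ all have the same size, and $Z_i$, $b_i$, $Z_{i'}$ occur in this order when $i < i'$. There are $i < i'$ such that $c$ has constant value $\tau$ on $(Z_i \cup b_i) \times (Z_{i'} \cup b_{i'})$. Then $b_{i'}$ and any large enough $k \in Z_i$ are as required.

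\smallskip

We now read the values of $G$ as elements of $P \times \mu \times \nu$, using a fixed bijection. Let $F(k, \zeta) = (p, j)$ if $k < \zeta$ and $G(k, \zeta) = (w, p, j)$ with $w \subseteq z_\zeta$. Otherwise $F(k, \zeta)$ is undefined.

Suppose that $g$ and $Q$ are a counterexample to (2). For each limit $\xi < \nu$ let $\zeta_\xi \ge \xi$, $p_\xi$ and $a_\xi$ witness that $(Q, \xi)$ does not predict $g$ on $\dom(g) \cap \xi$, and let $w_\xi$ separate $\zeta_\xi$ from $a_\xi$. By Fodor's lemma there are $w$, $p$ and $\alpha$ such that $w_\xi = w$, $p_\xi = p$ and $a_\xi \cap \xi \subseteq \alpha$ for $\nu$ many $\xi$. Thinning out, we may assume that the corresponding sets $b_\xi = \{\xi, \zeta_\xi\} \cup (a_\xi \setminus \xi)$ are pairwise disjoint.

For $k \in \dom(g) \setminus \alpha$ let $f(k) = (w, p, j_k)$, where $Q(j_k) = g(k)$. Claim 2 gives one of our ordinals $\xi$ and $k \in \dom(f) \cap \xi$ with $G(k, \zeta) = f(k)$ for all $\zeta \in b_\xi$. Then $F(k, \zeta_\xi) = (p, j_k)$. For $\zeta' \in a_\xi$ the value $F(k, \zeta')$ is undefined, because either $\zeta' < \alpha \le k$, or $\zeta' \in b_\xi$ and $w \not\subseteq z_{\zeta'}$. This contradicts the choice of $\zeta_\xi$, $p_\xi$ and $a_\xi$.
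\end{proof}

A {\em code} is a tuple $(\beta, \delta, Q, \zeta)$ where $\beta < \delta < \kappa$, $Q : \nu \to [\delta]^{<\omega}$ and $\zeta < \nu$.

\begin{lemma} \label{codelemma}
Assume $\nu < \kappa$ and one of (a) and (b). There are $F$ and a set $\mathcal C$ of $\kappa$ many codes with the following property. Suppose that $\beta < \delta_\beta < \kappa$ and $u_\beta : \nu \to [\delta_\beta]^{<\omega}$ for each $\beta < \kappa$. Then there are an unbounded $B \subseteq \kappa$, a set $R$ with $\vert R \vert^+ < \kappa$, and for each $\beta \in B$ a code $(\beta, \delta_\beta, Q_\beta, \zeta_\beta) \in \mathcal C$ and a set $Y_\beta \subseteq \nu$, such that:
\begin{enumerate}
\item $(Q_\beta, \zeta_\beta)$ predicts the function $g_\beta(k) = u_\beta(k) \setminus \beta$ on $Y_\beta$.
\item $(k, u_\beta(k) \cap \beta) \in R$ for all $k \in Y_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
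Take $F$ from the first part of Lemma \ref{predlemma} if (a) holds, and from the second part otherwise. For each $\delta < \kappa$ choose a family of at most $\kappa$ functions $Q : \nu \to [\delta]^{<\omega}$. In the first case we require that every function from $\mu$ to $[\delta]^{<\omega}$ is a restriction of one of them. In the second we require that every subset of $[\delta]^{<\omega}$ of size at most $\nu$ is contained in the range of one of them. Let $\mathcal C$ consist of all codes $(\beta, \delta, Q, \zeta)$ with $Q$ in the family chosen for $\delta$.

Suppose first that $\kappa$ is not the successor of a cardinal of cofinality at most $\mu$. For each $\beta \in \Cof(\nu)$, Lemma \ref{predlemma} gives a code and a set $Y_\beta$ of size at most $\mu$ satisfying (1). By Fodor's lemma there is $\alpha < \kappa$ such that for $\kappa$ many $\beta$ the pairs in (2) all lie in $\nu \times [\alpha]^{<\omega}$. If $\kappa$ is a limit cardinal let $R$ be this set. If $\kappa = \lambda^+$, enumerate it in type $\lambda$, allowing repetitions. Since $\cf(\lambda) > \mu$, some proper initial segment $R$ of the enumeration works for $\kappa$ many $\beta$.

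Suppose now that $\kappa = \lambda^+$ with $\cf(\lambda) \le \mu$. Then (b) holds and $\nu^+ < \lambda$. Applying Fodor's lemma on $\Cof(\nu^+)$, we find $\alpha < \kappa$ such that for $\kappa$ many $\beta$ we have $u_\beta(k) \cap \beta \subseteq \alpha$ for all $k$. Write $[\alpha]^{<\omega} = \bigcup_{i < \mu} R_i$ with $\vert R_i \vert < \lambda$. There is $i$ such that $D_\beta = \{k : u_\beta(k) \cap \beta \in R_i\}$ has size $\nu$ for $\kappa$ many $\beta$. Let $R = \nu \times R_i$, and apply the second part of Lemma \ref{predlemma} to $g_\beta \restriction D_\beta$.
\end{proof}

\subsection*{The trees}

Assume $\nu < \kappa$ and one of (a) and (b). Fix $F$ and $\mathcal C$ as in Lemma \ref{codelemma}, and enumerate $\mathcal C$ without repetitions as $(c^\xi)_{\xi < \kappa}$. Fix a set $S \subseteq \kappa \cap \Cof(\omega)$ and a coherent sequence $(C_\gamma)_{\gamma < \kappa}$ avoiding $S$, with $\otp(C_\sigma) = \omega$ for $\sigma \in S$. We set things up generally enough to serve also in Section \ref{further}, where $S$ will be empty.

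A {\em step of $\gamma$} is a pair $s = (C_\gamma \cap (\varepsilon + 1), s^*)$, where $\varepsilon \in C_\gamma \setminus \acc(C_\gamma)$ and
\[
 s^* = \begin{cases} \gamma & \text{if } \gamma \in S, \\ \varepsilon + 1 & \text{if } \gamma \notin S. \end{cases}
\]
We write $s^+ = \varepsilon$. We let $s^-$ be the largest element of $C_\gamma$ below $\varepsilon$, or $0$ if there is none. Note that $s^* \le \gamma$, and that a step of $\sigma \in S$ is a step of no other ordinal. If $\beta \in \acc(C_\gamma)$ then $\beta, \gamma \notin S$, and the steps of $\beta$ are the steps $s$ of $\gamma$ with $s^+ < \beta$.

A move from $\gamma$ to $\varepsilon$ in a walk {\em uses} the step $s$ of $\gamma$ with $s^+ = \varepsilon$, if there is one. Every move of a walk uses a step, except possibly the last.

We define finite sets of steps $\Sigma(s)$ and $\Sigma(\beta, \gamma)$, for $s$ a step of $\gamma$ and $\beta \le \gamma$, by recursion on $\gamma$. Given $s$, let $s_0, \dots, s_n = s$ list in increasing order the finitely many steps $s'$ of $\gamma$ such that $s'^+ \le s^+$ and no point of $\acc(C_\gamma)$ lies between $s'^+$ and $s^+$. This list depends only on $s$. Let
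\[
 \Sigma(s) = \{s_0, \dots, s_n\} \cup \bigcup_{i \le n} \Sigma(s_i^-, s_i^+).
\]
Let $\Sigma(\beta, \gamma)$ be the union of the sets $\Sigma(s)$ for $s$ used by the walk from $\gamma$ to $\beta$. By induction each member of $\Sigma(\beta, \gamma)$ is a step of an ordinal which is at most $\gamma$, and $\Sigma(s') \subseteq \Sigma(s)$ whenever $s' \in \Sigma(s)$.

\begin{remark} \label{sigmaremark}
Let $s$ be a step of $\gamma$ and let $s^- < \delta < s^*$. If $\gamma \notin S$ then $\Sigma(\delta, \gamma) = \Sigma(s) \cup \Sigma(\delta, s^+)$, and if $\gamma \in S$ then $s$ determines $\gamma$. So $\Sigma(\delta, \gamma)$ depends only on $s$ and $\delta$. Moreover every $s' \ne s$ in this set has $s'^* < s^*$, unless $\gamma \in S$ and $s'$ is another step of $\gamma$.
\end{remark}

A {\em modification} is a function $m$ on the set of steps, such that $m(s)$ is a finite subset of $[s^-, \delta)$ for some $\delta < s^*$. Given $m$ we define $t(\gamma) \subseteq \gamma$ recursively by
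\[
 t(\gamma) = \bigoplus_{s \text{ a step of } \gamma} \bigl( (t(s^+) \setminus s^-) \oplus m(s) \bigr).
\]
This makes sense because each ordinal lies in only finitely many summands. If $\gamma \notin S$ then the summand for $s$ is contained in $[s^-, s^+)$, so $t(\gamma) \cap \beta = t(\beta)$ for all $\beta \in \acc(C_\gamma)$.

\begin{lemma} \label{coherelemma}
\begin{enumerate}
\item For $\beta \le \gamma$ we have $(t(\gamma) \cap \beta) \oplus t(\beta) \subseteq \bigcup \{m(s) : s \in \Sigma(\beta, \gamma)\}$.
\item Let $s$ be a step of $\gamma$, let $s^- < \delta < s^*$ and let $m(s) \subseteq \delta$. If $m(s') = \emptyset$ for all $s' \in \Sigma(\delta, \gamma) \setminus \{s\}$, then $t(\gamma) \cap \delta = t(\delta) \oplus m(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction on $\gamma$. It is clear if $\beta = \gamma$ or $\beta \in \acc(C_\gamma)$. Otherwise the first move of the walk from $\gamma$ to $\beta$ uses a step $s$. Let $s_0, \dots, s_n$ be as in the definition of $\Sigma(s)$, and write $\equiv$ for equality outside the union displayed in (1).

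We show by induction on $i$ that $t(\gamma) \cap s_i^+ \equiv t(s_i^+)$. On $[s_i^-, s_i^+)$ this is immediate from the definition of $t(\gamma)$. Below $s_i^-$ we have
\[
 t(\gamma) \cap s_i^- \equiv t(s_i^-) \equiv t(s_i^+) \cap s_i^-.
\]
The first equivalence holds because $s_i^-$ is $0$, or is in $\acc(C_\gamma)$, or is $s_{i-1}^+$. The second holds by (1) for $s_i^+$. Finally $t(\gamma) \cap \beta \equiv t(s^+) \cap \beta \equiv t(\beta)$, by (1) for $s^+$.

For (2), let $t'$ be computed from the modification which agrees with $m$ except that its value at $s$ is empty. No ordinal below $s^*$ has $s$ as a step, so $t'(\varepsilon) = t(\varepsilon)$ for $\varepsilon < s^*$. Every step $s'$ of $\gamma$ whose summand can meet $\delta$ has $s'^+ < s^*$. Hence $t(\gamma) \cap \delta = (t'(\gamma) \cap \delta) \oplus m(s)$, and by (1) we have $t'(\gamma) \cap \delta = t'(\delta) = t(\delta)$.
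\end{proof}

The trees depend on two more parameters. For each step $s$ we are given an ordinal $r(s) < \nu$ and a set $A(s) \subseteq \kappa$ of size at most $\mu$. Let $K(s)$ be the set of codes $c^\xi = (\beta, \delta, Q, \zeta)$ such that $\xi \in A(s)$, $s^- \le \beta$ and $\delta < s^*$. Give the members of $K(s)$ distinct indices less than $\mu$.

Partition $\nu$ into unbounded sets $L_r$ for $r < \nu$. We choose a {\em label} $\ell(s) \in L_{r(s)}$ for each step $s$ so that:
\begin{enumerate}
\item[(L1)] For each $\sigma \in S$, the steps of $\sigma$ have distinct labels.
\item[(L2)] If $s$ is a step of $\gamma$ and $(\beta, \delta, Q, \zeta) \in K(s)$, then $\ell(s) \ge \zeta$ and no member of $\Sigma(\delta, \gamma) \setminus \{s\}$ has label $\ell(s)$.
\end{enumerate}
By Remark \ref{sigmaremark} we may do this by recursion on $s^*$, treating the steps of each $\sigma \in S$ in turn. Each new label only has to exceed at most $\mu$ many ordinals below $\nu$.

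For $k < \nu$ we define a modification $m_k$. If $F(k, \ell(s)) = (p, j)$ and $K(s)$ has a member $(\beta, \delta, Q, \zeta)$ with index $p$, let $m_k(s) = Q(j) \setminus \beta$. In all other cases let $m_k(s) = \emptyset$. Let $t_k$ be computed from $m_k$, and let
\[
 T_k = \{ (\gamma, y) : \gamma < \kappa, \ y \subseteq \gamma, \ y \oplus t_k(\gamma) \text{ is finite} \},
\]
where $(\beta, x) \le (\gamma, y)$ iff $\beta \le \gamma$ and $x = y \cap \beta$.

By Lemma \ref{coherelemma}, $T_k$ is closed under restriction and every node extends to every higher level. The levels have size less than $\kappa$. Every node has two immediate successors, so a chain of size $\kappa$ would yield an antichain of size $\kappa$. Thus $T_k$ is $\kappa$-Souslin unless it has an antichain of size $\kappa$.

Say that a code is {\em visible from $\gamma$} if it belongs to $K(s)$, where $s$ is a step of some $\gamma' \le \gamma$ and no member of $\Sigma(\gamma', \gamma)$ has label $\ell(s)$.

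\begin{lemma} \label{mainlemma}
Suppose that no $T_k$ is $\kappa$-Souslin. Then there are an infinite cardinal $\theta$ with $\theta^+ < \kappa$, an unbounded $B \subseteq \kappa$, and codes $c^{\xi_\beta} = (\beta, \delta_\beta, Q_\beta, \zeta_\beta)$ for $\beta \in B$, such that:
\begin{enumerate}
\item $\max(\delta_\beta, \xi_\beta) < \min(\beta', \xi_{\beta'})$ for $\beta < \beta'$ in $B$.
\item For each $\gamma < \kappa$, at most $\theta$ of these codes are visible from $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an antichain of size $\kappa$ in each $T_k$. For each $\beta < \kappa$ choose $\delta_\beta < \kappa$ so that every one of these antichains has a node with height in $[\beta, \delta_\beta)$. Extend such a node of $T_k$ to a node $(\delta_\beta, y^k_\beta)$, and let $u_\beta(k) = y^k_\beta \oplus t_k(\delta_\beta)$.

Apply Lemma \ref{codelemma} to get $B$, $R$, the codes and the sets $Y_\beta$, and let $\theta = \vert R \vert + \mu$. The codes are distinct, so we may thin out $B$ to satisfy (1). Then for each $k$ the nodes $(\delta_\beta, y^k_\beta)$ for $\beta \in B$ are pairwise incomparable, since they extend distinct members of an antichain.

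Suppose that $c^{\xi_\beta}$ is visible from $\gamma$, as witnessed by $s$ and $\gamma'$. Let $p$ be its index in $K(s)$, and let $a$ be the set of labels of the members of
\[
 \Sigma = \Sigma(\gamma', \gamma) \cup (\Sigma(\delta_\beta, \gamma') \setminus \{s\}).
\]
By visibility and (L2), $\ell(s) \notin a$ and $\ell(s) \ge \zeta_\beta$. So there are $k \in Y_\beta$ and $j$ such that $F(k, \ell(s)) = (p, j)$, $Q_\beta(j) = u_\beta(k) \setminus \beta$, and $F(k, \zeta')$ is undefined for $\zeta' \in a$. This means that $m_k(s) = u_\beta(k) \setminus \beta$ and $m_k(s') = \emptyset$ for $s' \in \Sigma$. By the two parts of Lemma \ref{coherelemma},
\[
 t_k(\gamma) \cap \delta_\beta = t_k(\gamma') \cap \delta_\beta = t_k(\delta_\beta) \oplus (u_\beta(k) \setminus \beta).
\]
Setting $x = u_\beta(k) \cap \beta$, we have found $(k, x) \in R$ such that
\[
 y^k_\beta = (t_k(\gamma) \oplus x) \cap \delta_\beta.
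\]
For fixed $\gamma$, two different values of $\beta$ cannot give the same pair $(k, x)$, since the corresponding nodes of $T_k$ would be comparable. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{clubthm}]
Let $S$, $(A_\sigma)_{\sigma \in S}$ and $(C_\gamma)_{\gamma < \kappa}$ witness $W(\kappa, \mu)$, with $\otp(C_\sigma) = \omega$ for $\sigma \in S$. Let $r(s) = 0$ for all $s$. Let $A(s) = A_\sigma$ if $s$ is a step of $\sigma \in S$, and $A(s) = \emptyset$ otherwise. Suppose that no $T_k$ is $\kappa$-Souslin, and apply Lemma \ref{mainlemma}.

Given $\alpha < \kappa$, let $H = \{\xi_\beta : \beta \in B \setminus \alpha\}$ and find $\sigma \in S$ with $\sup(H \cap A_\sigma) = \sigma$. By (1) of Lemma \ref{mainlemma}, the ordinals $\beta \in B \setminus \alpha$ with $\xi_\beta \in A_\sigma$ are cofinal in $\sigma$ and satisfy $\delta_\beta < \sigma$. So for every step $s$ of $\sigma$, the set $K(s)$ contains $c^{\xi_\beta}$ for some $\beta \in B \cap [\alpha, \sigma)$.

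Let $\gamma \ge \sigma$. Since $\Sigma(\sigma, \gamma)$ is finite, by (L1) some step of $\sigma$ has a label which does not occur in $\Sigma(\sigma, \gamma)$. So some $c^{\xi_\beta}$ with $\beta \in B \cap [\alpha, \sigma)$ is visible from $\gamma$.

As $\theta^+ < \kappa$ we may choose $\theta^+$ many pairwise disjoint intervals $[\alpha, \sigma)$ of this kind, and $\gamma < \kappa$ above them all. This contradicts (2) of Lemma \ref{mainlemma}.
\end{proof}

\subsection*{Obtaining the weak club principle}

At successors of singular cardinals we need no hypothesis about how $V$ is obtained from $L$. The diagonalisation in the next proof is of the kind introduced by Kunen for $\diamondsuit$, and used at successors of singular cardinals in \cite{ShelahDiamonds, RinotRelative}.

\begin{theorem} \label{singthm}
Let $\lambda$ be singular and $\kappa = \lambda^+$. Assume that $\square_\lambda$ holds, that $\cf([\kappa]^\theta) = \kappa$ for all uncountable cardinals $\theta < \lambda$, and that $\square(\mu^+)$ holds for unboundedly many regular $\mu < \lambda$. Then there is a $\kappa$-Souslin tree.

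In particular, if $0^\sharp$ does not exist then there is a $\lambda^+$-Souslin tree for every singular $\lambda$.
\end{theorem}

\begin{proof}
The last assertion follows from the first by (F3) and (F4). For the first it is enough to prove $W(\kappa, \mu)$ for some $\mu < \lambda$, since we can then increase $\mu$ until hypothesis (b) of Theorem \ref{clubthm} holds.

Let $(C_\gamma)_{\gamma < \kappa}$ witness $\square_\lambda$ and let $\chi = \cf(\lambda)^+$. If $\cf(\gamma) = \chi$ then $\otp(C_\gamma) < \lambda$. So there is $\eta^* < \lambda$ such that $\otp(C_\gamma) = \eta^*$ for stationarily many $\gamma \in \Cof(\chi)$. Let $\theta = \vert \eta^* \vert$, and fix:
\begin{itemize}
\item Cardinals $\mu_i \ge \theta$ for $i < \cf(\lambda)$, cofinal in $\lambda$.
\item A cofinal family $\{Z_\xi : \xi < \kappa\} \subseteq [\kappa]^\theta$.
\item Surjections $e_\varepsilon : \lambda \to \varepsilon$ for $0 < \varepsilon < \kappa$.
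\end{itemize}

For $\eta \in \eta^* \cap \Cof(\omega)$ let $S_\eta = \{\sigma : \otp(C_\sigma) = \eta\}$. Deleting the first $\eta + 1$ points from each $C_\gamma$ of order type greater than $\eta$ gives a coherent sequence avoiding $S_\eta$. For $\sigma \in S_\eta$ and $i < \cf(\lambda)$ let
\[
 A^i_\sigma = \sigma \cap \bigcup \{ Z_\xi : \xi \in e_\varepsilon[\mu_i] \text{ for some nonzero } \varepsilon \in C_\sigma \},
\]
a set of size at most $\mu_i$. We claim that $(A^i_\sigma)_{\sigma \in S_\eta}$ witnesses $W(\kappa, \mu_i)$ for some $i$ and $\eta$.

If not, choose a counterexample $H_{i, \eta}$ for each of the at most $\theta$ many pairs $(i, \eta)$. For $\alpha < \kappa$ choose $\xi(\alpha)$ so that $Z_{\xi(\alpha)}$ meets every $H_{i, \eta} \setminus \alpha$. Take $\gamma \in \Cof(\chi)$ with $\otp(C_\gamma) = \eta^*$, such that $\xi(\alpha) < \gamma$ and $\sup(Z_{\xi(\alpha)}) < \gamma$ for all $\alpha < \gamma$. For $\alpha < \gamma$ choose $\varepsilon(\alpha) \in C_\gamma$ above $\xi(\alpha)$ and $\sup(Z_{\xi(\alpha)})$.

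Since $\cf(\gamma) > \cf(\lambda)$, there is $i$ such that $\xi(\alpha) \in e_{\varepsilon(\alpha)}[\mu_i]$ for cofinally many $\alpha < \gamma$. Choose such ordinals $\alpha_n$ for $n < \omega$ with $\varepsilon(\alpha_n) < \alpha_{n+1}$, and let $\sigma = \sup_n \alpha_n$. Then $\sigma \in \acc(C_\gamma)$, so $\sigma \in S_\eta$ for some $\eta$ and each $\varepsilon(\alpha_n)$ is in $C_\sigma$. It follows that $A^i_\sigma$ contains every $Z_{\xi(\alpha_n)}$, and so $\sup(H_{i, \eta} \cap A^i_\sigma) = \sigma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose that $\kappa$ is not weakly compact in $L$. By (F3), $0^\sharp$ does not exist. Since $\SH_\kappa$ holds, Theorem \ref{singthm} shows that $\kappa$ is not the successor of a singular cardinal.

Work in $L$ and let $S$ be as in (F1). By $\diamondsuit(S)$ there are functions $f_\sigma : [\sigma]^{<\omega} \to \sigma$ for $\sigma \in S$ such that every $f : [\kappa]^{<\omega} \to \kappa$ extends some $f_\sigma$. Let $A_\sigma$ be a countable cofinal subset of $\sigma$ closed under $f_\sigma$. Then $\{A_\sigma : \sigma \in S\}$ is stationary in $[\kappa]^{\aleph_0}$.

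By properness this set is still stationary in $V$. Given an unbounded $H \subseteq \kappa$ in $V$, some $A_\sigma$ is therefore closed under the map $\alpha \mapsto \min(H \setminus \alpha)$, and then $\sup(H \cap A_\sigma) = \sigma$. So $W(\kappa, \aleph_0)$ holds in $V$.

If $2^{\aleph_0} \le \kappa$, then $\kappa^{\aleph_0} \le \cf([\kappa]^{\aleph_1}) \cdot 2^{\aleph_0} = \kappa$ by (F3). So hypothesis (a) of Theorem \ref{clubthm} holds with $\mu = \aleph_0$. If $\kappa \ge \aleph_3$ and $\aleph_2$ is not weakly compact in $L$, then by (F2) and (F3) hypothesis (b) holds with $\mu = \aleph_1$. In either case there is a $\kappa$-Souslin tree, contrary to assumption.
\end{proof}

Combining Theorem \ref{mainthm} with the theorem of Laver and Shelah \cite{LS}, we obtain an exact result.

\begin{corollary}
Assume $V = L$ and let $\mu$ be an infinite cardinal. The following are equivalent:
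\begin{enumerate}
\item There is a weakly compact cardinal above $\mu$.
\item Some $\mu^+$-directed closed poset forces $2^\mu = \mu^+$ and $\SH_{\mu^{++}}$.
\item Some proper poset forces that $\mu$ is a cardinal, $2^{\aleph_0} \le \mu^{++}$ and $\SH_{\mu^{++}}$ holds.
\end{enumerate}
\end{corollary}

\section{Further results} \label{further}

When the sets $C_\gamma$ are short we can do without the weak club principle, because the steps of a walk can between them try every code. This gives a lower bound which is valid in all models.

\begin{theorem} \label{squarethm}
Let $\mu$ be an infinite cardinal. If $\square_{\mu^+}$ holds and $2^\mu \le \mu^{++}$, then there is a $\mu^{++}$-Souslin tree.
\end{theorem}

\begin{proof}
Let $\nu = \mu^+$ and $\kappa = \nu^+$. By Hausdorff's formula hypothesis (a) of Theorem \ref{clubthm} holds. We run the construction of Section \ref{main} with $S = \emptyset$ and a $\square_\nu$-sequence $(C_\gamma)_{\gamma < \kappa}$.

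Let $r(s)$ be the largest order type of the first coordinate of a member of $\Sigma(s)$. This is a variant of Todorcevic's function $\rho$ \cite{Todorcevic}. We have $r(s) < \nu$, and $r(s') \le r(s)$ for $s' \in \Sigma(s)$.

For $\gamma < \kappa$ and $r < \nu$, let $N(\gamma, r)$ be the set of $\sigma \le \gamma$ such that the walk $\gamma_0 > \dots > \gamma_n$ from $\gamma$ to $\sigma$ has $\otp(C_{\gamma_i} \cap \sigma) \le r$ for all $i < n$. This finite sequence of order types determines $\sigma$, so $\vert N(\gamma, r) \vert \le \mu$. Fix surjections $e_\sigma : \nu \to \sigma$ for $0 < \sigma < \kappa$, and let
\[
 A(s) = \bigcup \{ e_\sigma[r(s)] : 0 < \sigma \in N(s^+, r(s)) \}.
\]

Suppose that no $T_k$ is $\kappa$-Souslin and apply Lemma \ref{mainlemma}, noting that $\theta \le \mu$. For each limit point $\sigma$ of $B$ of cofinality $\omega$, choose a countable cofinal set $B_\sigma \subseteq B \cap \sigma$. Choose $\eta_\sigma < \nu$ so that $\otp(C_\sigma) \le \eta_\sigma$ and $\xi_\beta \in e_\sigma[\eta_\sigma]$ for all $\beta \in B_\sigma$. There are $\eta < \nu$ and a set $X$ of $\nu$ many such $\sigma$, with $\eta_\sigma = \eta$ and $\sup(X \cap \sigma) < \sigma$ for all $\sigma \in X$. Fix $\gamma < \kappa$ above $X$.

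Let $\sigma \in X \setminus N(\gamma, \eta)$, and let $\gamma_0 > \dots > \gamma_n$ be the walk from $\gamma$ to $\sigma$. If the move from $\gamma_i$ uses a step $s$ then $\otp(C_{\gamma_i} \cap \sigma) \le r(s)$. Otherwise $\otp(C_{\gamma_i} \cap \sigma) = \otp(C_\sigma) \le \eta$. So the walk uses a step at which $r$ exceeds $\eta$. Among the steps used by the walk let $s$ be the first with $r(s)$ maximal, say the one used by the move from $\gamma_i$.

Then $s^- < \sigma \le s^+$, $r(s) > \eta$ and $\sigma \in N(s^+, r(s))$. Choosing $\beta \in B_\sigma$ above $s^-$ and $\sup(X \cap \sigma)$, we have $c^{\xi_\beta} \in K(s)$.

The walk from $\gamma$ to $\gamma_i$ is $\gamma_0 > \dots > \gamma_i$. By the choice of $s$, every $s' \in \Sigma(\gamma_i, \gamma)$ has $r(s') < r(s)$, and hence $\ell(s') \ne \ell(s)$. So $c^{\xi_\beta}$ is visible from $\gamma$.

There are $\nu$ many $\sigma \in X \setminus N(\gamma, \eta)$, and they give distinct values of $\beta$. This contradicts Lemma \ref{mainlemma}.
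\end{proof}

By (F2) we obtain the following, which includes the case $\mu = \aleph_0$ not covered by \cite{LHR}.

\begin{corollary}
If $2^\mu \le \mu^{++}$ and $\SH_{\mu^{++}}$ holds, then $\mu^{++}$ is Mahlo in $L$. In particular CH${}+\SH_{\aleph_2}$ implies that $\aleph_2$ is Mahlo in $L$.
\end{corollary}

Two problems remain. The first is whether CH${}+\SH_{\aleph_2}$ implies outright that $\aleph_2$ is weakly compact in $L$. The proof of Theorem \ref{mainthm} shows that in a counterexample $W(\aleph_2, \aleph_0)$ fails, and some constructible stationary set of countable sets has lost its stationarity. The second is whether $\SH_{\aleph_2}$ needs any large cardinal when $2^{\aleph_0} > \aleph_2$. Our methods give nothing in that case, because the second part of Lemma \ref{predlemma} requires $\nu \ge \aleph_2$.

\begin{thebibliography}{99}

\bibitem{CDN} J.~Cummings, M.~D{\v z}amonja and I.~Neeman, {\em Iteration of strongly $\kappa^+$-cc forcing posets}, arXiv preprint, 2018.

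\bibitem{Devlin} K.~J.~Devlin, {\em Constructibility}, Springer, 1984.

\bibitem{IR} T.~Inamdar and A.~Rinot, {\em Was Ulam right? I: Basic theory and subnormal ideals}, arXiv:2107.05136.

\bibitem{Jensen} R.~B.~Jensen, {\em The fine structure of the constructible hierarchy}, Ann. Math. Logic 4 (1972).

\bibitem{LHR} C.~Lambie-Hanson and A.~Rinot, {\em A forcing axiom deciding the generalized Souslin Hypothesis}, Canad. J. Math. 71 (2019); arXiv:1708.06932.

\bibitem{LS} R.~Laver and S.~Shelah, {\em The $\aleph_2$-Souslin hypothesis}, Trans. Amer. Math. Soc. 264 (1981).

\bibitem{RinotRelative} A.~Rinot, {\em A relative of the approachability ideal, diamond and non-saturation}, J. Symbolic Logic 75 (2010).

\bibitem{RinotGCH} A.~Rinot, {\em Higher Souslin trees and the GCH, revisited}, Adv. Math. 311 (2017).

\bibitem{RZ} A.~Rinot and J.~Zhang, {\em Complicated colorings, revisited}, Ann. Pure Appl. Logic 174 (2023); arXiv:2202.09902.

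\bibitem{Schimmerling} E.~Schimmerling, {\em Coherent sequences and threads}, Adv. Math. 216 (2007).

\bibitem{ShelahMA} S.~Shelah, {\em A weak generalization of MA to higher cardinals}, Israel J. Math. 30 (1978).

\bibitem{ShelahDiamonds} S.~Shelah, {\em Diamonds}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem{SS1} S.~Shelah and L.~Stanley, {\em $S$-forcing, I. A ``black-box'' theorem for morasses, with applications to super-Souslin trees}, Israel J. Math. 43 (1982).

\bibitem{SS2} S.~Shelah and L.~Stanley, {\em Generalized Martin's axiom and Souslin's hypothesis for higher cardinals}, Israel J. Math. 43 (1982).

\bibitem{ST} R.~M.~Solovay and S.~Tennenbaum, {\em Iterated Cohen extensions and Souslin's problem}, Ann. of Math. 94 (1971).

\bibitem{Todorcevic} S.~Todorcevic, {\em Partitioning pairs of countable ordinals}, Acta Math. 159 (1987).

\end{thebibliography}

\end{document}
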